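\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}

\begin{document}
\title[Large ground states of the cubic--quintic equation]{Asymptotic stability in energy space of large ground states for the cubic--quintic Schr\"odinger equation in three dimensions}
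\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic--quintic nonlinear Schr\"odinger equation in $\R^3$. We prove that its ground states of large mass are asymptotically stable in $H^1$, except for at most countably many frequencies. We assume no symmetry of the data, no spectral condition and no Fermi Golden Rule (FGR), although the number of internal modes tends to infinity with the mass. The proof uses a criterion, valid for general nonlinearities, in which the (FGR) is replaced by the absence of formal breathers.
\end{abstract}
\maketitle

\section{Introduction}
We study solutions near standing waves of
\begin{equation}\label{NLS}
iu_t+\Delta u+\beta(|u|^2)u=0,\qquad u(0)=u_0\in H^1(\R^3),
\tag{NLS}
\end{equation}
and above all the cubic--quintic equation
\begin{equation}\label{CQ}
\beta(s)=4s-3s^2 .
\end{equation}
A scaling turns \eqref{CQ} into $\beta(s)=s-s^2$ and multiplies frequencies by $3/16$. A ground state is a positive radial solution $\phi_\omega\in H^1$ of $\Delta\phi-\omega\phi+\beta(\phi^2)\phi=0$. We call $\phi_{\omega_0}$ \emph{asymptotically stable} if, whenever $\varepsilon:=\|u_0-\phi_{\omega_0}\|_{H^1}$ is small enough, the solution is global and
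\begin{equation}\label{AS}
\lim_{t\to\infty}\big\|u(t)-e^{i\gamma(t)}(e^{iv_+\cdot x/2}\phi_{\omega_+})(\cdot-X(t))-e^{it\Delta}u_+\big\|_{H^1}=0
\end{equation}
for some $C^1$ functions $\gamma$, $X$ and some $\omega_+,v_+,u_+$ with $|\omega_+-\omega_0|+|v_+|+\|u_+\|_{H^1}\le C\varepsilon$.

The theory goes back to Soffer and Weinstein \cite{SW1} and to Buslaev and Perelman \cite{BP}. Its main obstacle is the presence of nonzero eigenvalues of the linearization, the internal modes. They are expected to be damped by the Fermi Golden Rule (FGR) of \cite{Si,SW2}. Zhou and Sigal \cite{GS} treated one mode far from the continuous spectrum. Cuccagna and Mizumachi \cite{CM} worked in the energy space and deduced the sign of the damping from orbital stability. Many modes and moving solitons were treated in \cite{Cu1,Cu2,Ba,CMa2}.

All these theorems are conditional. They assume that there are no embedded eigenvalues or threshold resonances, that the eigenvalues are nonresonant, and that the (FGR) coefficients are nondegenerate. The survey \cite{CMa1} stresses that the last condition had been checked only in very special situations. It has since been verified for some one dimensional equations with a single mode \cite{Ma,Ri}, see also \cite{CMa3}. Embedded eigenvalues have been excluded in dimension one \cite{CGP} and for pure powers \cite{LY,Ki}. We know of no explicit equation \eqref{NLS} in $\R^3$ for which a ground state with internal modes has been proved to be asymptotically stable.

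In the present paper we prove such a result for \eqref{CQ}, the standard three dimensional model with stable solitons. It has a unique ground state for each $\omega\in(0,1)$. As $\omega\to1$ the mass tends to infinity and $\phi_\omega$ is orbitally stable, see \cite{KOPV,LRN,CS}.

\begin{theorem}\label{thm:main}
Let $\beta(s)=4s-3s^2$. There exist $\omega_1\in(0,1)$ and a countable set $\mathcal E$, closed in $(\omega_1,1)$, such that $\phi_\omega$ is asymptotically stable for every $\omega\in(\omega_1,1)\setminus\mathcal E$.
\end{theorem}

\begin{remark}
For large mass, the minimizer of the energy at fixed mass is a $\phi_\omega$ with $\omega$ close to $1$, see \cite{LRN}. So these minimizers are asymptotically stable for all but countably many large masses.
\end{remark}
\begin{remark}
For $\omega$ near $1$, $\phi_\omega$ looks like a liquid drop of radius $R\approx(1-\omega)^{-1}$. It carries sound waves and capillary waves, a picture familiar in physics \cite{Ko,AAA}. The number of modes and the order at which they radiate are unbounded as $R\to\infty$, and the nonradial eigenvalues are multiple. We do not compute the (FGR) coefficients. We fix the order, continue the condition that nothing radiates analytically in $\omega$, and reach a contradiction as $R\to\infty$. Analyticity in a parameter was used for low order (FGR) in \cite{CMa3}.
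\end{remark}
\begin{remark}
The number $\omega_1$ is not explicit, and we do not show that $\mathcal E$ is empty. The orbitally stable ground states with $\omega\le\omega_1$ are not covered.
\end{remark}

Theorem \ref{thm:main} rests on a criterion for general $\beta$. A \emph{formal breather} at $\omega$ consists of a number $\lambda>0$ and a formal power series $(U,V)=(\phi_\omega,\phi_\omega)+\sum_{N\ge1}\zeta^N(U_N,V_N)$ which solves
\begin{equation}\label{FB}
\begin{aligned}
\lambda\zeta\pd_\zeta U+\Delta U-\omega U+\beta(UV)U&=0,\\
-\lambda\zeta\pd_\zeta V+\Delta V-\omega V+\beta(UV)V&=0.
\end{aligned}
\end{equation}
The coefficients $(U_N,V_N)$ are required to be smooth, exponentially decaying, of finite degree in the angular variables, and not all zero. Here $\beta$ is expanded at $\phi_\omega^2$, and $U$, $V$, $\zeta$ play the roles of $e^{-i\omega t}u$, $e^{i\omega t}\bar u$, $e^{-i\lambda t}$. The assumptions are as follows, with $L_+$ and $H_\omega$ defined in Section 2.
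\begin{itemize}
\item[(H1)] $\beta\in C^\infty(\R,\R)$, $\beta(0)=0$, and $|\beta^{(k)}(s)|\lesssim s^{2-k}$ for $s\ge1$, $0\le k\le4$.
\item[(H2)] There is a smooth family of ground states $\phi_\omega$ near $\omega_0>0$. At $\omega_0$, the operator $L_+$ has exactly one negative eigenvalue and no radial kernel, and $\frac d{d\omega}\|\phi_\omega\|_{L^2}^2>0$.
\item[(H3)] $H_{\omega_0}$ has no eigenvalues or resonances in its essential spectrum.
\item[(H4)] The positive eigenvalues $\lambda_1,\dots,\lambda_n$, repeated with multiplicity, and a basis $\xi_1,\dots,\xi_n$ of real eigenvectors of finite angular degree, depend smoothly on $\omega$ near $\omega_0$. For each $m\in\Z^n$ we have $\sum m_j\lambda_j(\omega_0)\ne\omega_0$, and if $\sum m_j\lambda_j$ vanishes at $\omega_0$ then it vanishes near $\omega_0$.
\item[(H5)] There is no formal breather at $\omega_0$.
\end{itemize}

\begin{theorem}\label{thm:crit}
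Assume (H1)--(H5). Then $\phi_{\omega_0}$ is asymptotically stable.
\end{theorem}

\begin{remark}
The (FGR) hypotheses of \cite{CM,Cu1,CMa2} concern the first orders at which a combination of the $\lambda_j$ enters the continuous spectrum. (H5) only asks for an obstruction at some order, and (H4) allows resonances among the $\lambda_j$. We need both features for \eqref{CQ}.
\end{remark}
\begin{remark}
The profile of Section 3 is a version, to all orders, of the refined profile of Cuccagna and Maeda \cite{CMa2}. The motion of the soliton is handled by the method of Beceanu \cite{Be}. As in \cite{CM}, orbital stability takes the place of a sign condition.
\end{remark}

Section 2 collects linear estimates. Section 3 constructs the profile and turns (H5) into an inequality, and Section 4 proves Theorem \ref{thm:crit}. Section 5 studies \eqref{FB} for large drops, and Section 6 proves Theorem \ref{thm:main}. Two technical lemmas are proved in the Appendix.

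We end with some notation. We write $r=|x|$. The \emph{sector} $\ell$ consists of the functions $a(r)Y(x/r)$ with $Y$ a spherical harmonic of degree $\ell$, and we put $n_\ell=\ell(\ell+1)$. Simplicity in a sector refers to the radial factor. A function has \emph{degree} $\le L$ if it is a sum of elements of sectors $\ell\le L$. On a sphere, all norms of such functions are equivalent. The coefficient of $\zeta^N$ in a series $F$ is $F_N$ or $[F]_N$. Finally $\sigma_1,\sigma_3$ are the Pauli matrices and $L^{2,s}=\la x\ra^{-s}L^2$.

\section{Linearization and set up}
Let $\phi=\phi_\omega$ and $L_\pm=-\Delta+V_\pm$, where $V_-=\omega-\beta(\phi^2)$ and $V_+=V_--2\beta'(\phi^2)\phi^2$. The linearization is
\[
H_\omega=\frac12\begin{pmatrix}L_++L_-&L_+-L_-\\ L_--L_+&-L_+-L_-\end{pmatrix}=\sigma_3(-\Delta+\omega)+\cV_\omega .
\]
With $a=U+V$ and $b=U-V$, the equation $H_\omega(U,V)=\lambda(U,V)$ reads
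\begin{equation}\label{eig}
L_+a=\lambda b,\qquad L_-b=\lambda a .
\end{equation}
In Sections 2--4 we assume (H1)--(H4) and write $H=H_{\omega_0}=H_0+\cV$. The following facts are standard, see \cite{W,GSS,CPV,CMa2}. Solutions with small $\varepsilon$ are global and stay within $O(\varepsilon)$ in $H^1$ of the orbit $\{e^{i\gamma}\phi_{\omega_0}(\cdot-X)\}$. The spectrum of $H$ is real, and its essential spectrum is $\{|\tau|\ge\omega_0\}$. The nonzero eigenvalues are semisimple, and $H\sigma_1\xi_j=-\lambda_j\sigma_1\xi_j$. The generalized kernel $N_g(H)$ is spanned by $(\phi,-\phi)$, $x_j(\phi,-\phi)$, $\pd_\omega(\phi,\phi)$, $\pd_{x_j}(\phi,\phi)$. Let $P_d$ be the projection on the discrete spectrum and $P_c=1-P_d$.

\begin{lemma}[{\cite[\S1.2]{Be}}]\label{lem:Be}
Let $iF_t=HF+A(t)\sigma_3F+iv(t)\cdot\nabla F+\mathfrak g$, with $A$, $v$ real and sufficiently small in $L^\infty$. Then
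\[
\|P_cF\|_{L^\infty_tL^2_x\cap L^2_tL^6_x}\lesssim\|F(0)\|_{L^2}+\|\mathfrak g\|_{L^2_tL_x^{6/5}}+\|P_dF\|_{L^2_tL^6_x}.
\]
\end{lemma}

For $|\tau|>\omega_0$ let $R_0^\pm(\tau)=(H_0-\tau\mp i0)^{-1}$. By (H3) and the limiting absorption principle \cite{CPV,ES}, $1+R_0^\pm(\tau)\cV$ is invertible on $L^{2,-2}$, and
$R^\pm(\tau)=(1+R_0^\pm\cV)^{-1}R_0^\pm\colon L^{2,2}\to L^{2,-2}$
is norm continuous in $\tau$. Put $\cJ(\tau)=R^+(\tau)-R^-(\tau)$.

\begin{lemma}\label{lem:G}
For $|\Lambda|>\omega_0$ there is a space $\mathcal G_\Lambda\subset P_cC_0^\infty$, finite dimensional in each sector, on which $\cJ(\Lambda)$ is injective and which has the following property. For small $\eta>0$ and on functions of degree $\le L$, the map $(W,G)\mapsto(H-\Lambda)W+G$ is an isomorphism from $e^{-\eta\la x\ra}H^2\times\mathcal G_\Lambda$ onto $e^{-\eta\la x\ra}L^2$.
\end{lemma}
\begin{proof}
In each sector the values of $\cJ(\Lambda)=\cJ(\Lambda)P_c$ solve a system of ODEs, so $\cJ(\Lambda)$ has finite rank there. Choose a subspace of $P_cC_0^\infty$ which is mapped bijectively onto the range, and let $\mathcal G_\Lambda$ be the sum of these subspaces. Given $F$, take $G\in\mathcal G_\Lambda$ with $\cJ G=\cJ F$. Then $W=R^+(F-G)=R^-(F-G)$ is both outgoing and incoming, so by ODE asymptotics it decays exponentially. Conversely, $(H-\Lambda)W+G=0$ gives $W=-R^\pm G$. Hence $\cJ G=0$, and $G=W=0$.
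\end{proof}
We take $\mathcal G_{-\Lambda}=\sigma_1\overline{\mathcal G_\Lambda}$.

\section{Normal form expansions}
Let $z\in\C^n$. The \emph{frequency} of a monomial $z^m\bar z^{m'}$ is $\sum(m_j-m'_j)\lambda_j(\omega_0)$. We write $\xi_j=(\xi_j^1,\xi_j^2)$.

\begin{lemma}\label{lem:prof}
There are formal series in $(z,\bar z)$, namely complex $\Phi$, $g$, $Z_1,\dots,Z_n$ and real $Z_\gamma,Z_\omega\in\R$, $Z_X,Z_v\in\R^3$, such that
\begin{equation}\label{prof}
\mathcal D\Phi-\big(Z_\gamma+iZ_X\cdot\nabla+\tfrac12Z_v\cdot x\big)\Phi+\Delta\Phi+\beta(|\Phi|^2)\Phi=g,
\end{equation}
where $\mathcal D=i\big(Z_\omega\pd_\omega+\sum(Z_j\pd_{z_j}+\bar Z_j\pd_{\bar z_j})\big)$. Each coefficient is smooth in $\omega$ near $\omega_0$. Those of $\Phi$ and $g$ have finite degree and decay exponentially with all derivatives. Moreover:
\begin{itemize}
\item[(a)] up to $O(|z|^2)$ we have $\Phi=\phi_\omega+\sum(z_j\xi_j^1+\bar z_j\xi_j^2)$, $iZ_j=\lambda_j(\omega)z_j$ and $Z_\gamma=\omega$, while $Z_X,Z_\omega,Z_v,g$ vanish;
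\item[(b)] $Z_j$ contains only the frequency $\lambda_j(\omega_0)$, and $Z_\gamma,Z_X,Z_\omega,Z_v$ only the frequency $0$;
\item[(c)] $G:=(g,-\bar g)=\sum_{|\Lambda|>\omega_0}G_\Lambda$, where $G_\Lambda$ contains only the frequency $\Lambda$ and has coefficients in $\mathcal G_\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on the order. Let $W$ and $G'$ be the coefficients of $z^m\bar z^{m'}$ in $(\Phi,\bar\Phi)$ and in $G$, and let $\Lambda(\omega)=\sum(m_j-m_j')\lambda_j(\omega)$. Equation \eqref{prof} and its conjugate give
\[
(H_\omega-\Lambda(\omega))W+G'-T=\text{known terms}.
\]
Here $T$ depends linearly on the new coefficients of the $Z$'s. By (b), $T$ runs over $N_g(H_\omega)$ if $\Lambda(\omega_0)=0$. It runs over the span of the corresponding $\xi_j$ or $\sigma_1\xi_j$ if $\Lambda(\omega_0)$ is a nonzero eigenvalue, and otherwise $T=0$.

By (H4), $|\Lambda(\omega_0)|\ne\omega_0$. If $|\Lambda(\omega_0)|<\omega_0$, take $G'=0$ and $W$ in the kernel of the Riesz projection of $H$ at $\Lambda(\omega_0)$. If $|\Lambda(\omega_0)|>\omega_0$, use Lemma \ref{lem:G}. In both cases the left side is an isomorphism between spaces with a small exponential weight at $\omega_0$, hence also for nearby $\omega$. Uniqueness of the solution gives the reality conditions.
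\end{proof}

From now on the series are truncated at an order $K$, so that \eqref{prof} holds up to an exponentially decaying error $O(|z|^{K+1})$. By (H4), for $\omega$ near $\omega_0$ the monomials of frequency $\Lambda$ that occur below all have the same $\Lambda(\omega)$. Put
\[
G_\Lambda^{(j)}=(\mathcal D-\Lambda(\omega))^jG_\Lambda,\qquad0\le j\le K.
\]
By (a) and (b), $G^{(j)}_\Lambda$ contains only the frequency $\Lambda$ and is $O(|z|^{j+2})$. It takes values in a finite dimensional space, on which we fix a norm $|\cdot|$.

\begin{lemma}\label{lem:ND}
Assume (H5). If $K$ is large, then for $(\omega,z)$ near $(\omega_0,0)$,
\begin{equation}\label{ND}
|z|^K\lesssim\sum_\Lambda\sum_{j\le K}|G_\Lambda^{(j)}(\omega,z)| .
\end{equation}
\end{lemma}
\begin{proof}
Write $\lambda_j=\lambda_j(\omega_0)$. The \emph{holomorphic part} $F^h$ of a series $F$ is obtained by setting $\omega=\omega_0$ and $\bar z=0$. By (a) and (b), $Z_\gamma^h=\omega_0$, the holomorphic parts of $Z_X,Z_\omega,Z_v,\bar Z_j$ vanish, and $iZ_j^h=\lambda_jz_j+Y_j(z)$. The polynomial $Y_j$ involves only variables $z_k$ with $\lambda_k<\lambda_j$. Let $Y=\sum Y_j\pd_{z_j}$. The holomorphic part of $G_\Lambda^{(j)}$ is the polynomial $Y^jG_\Lambda^h$, which does not depend on $K$ once $K\ge\Lambda/\min\lambda_k$. Let $\mathcal C\subset\C^n$ be the common zero set of all the $Y^jG^h_\Lambda$.

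We claim that $\mathcal C\subset\{0\}$. The set $\mathcal C$ is closed and invariant under the flow of $Y$. It is also invariant under the scalings $z_j\mapsto t^{\chi(\lambda_j)}z_j$, $t>0$, where $\chi\colon\R\to\R$ is any $\Q$-linear map. Suppose that $c(t)$ is a nonzero integral curve of $Y$ in $\mathcal C$. Its components are polynomials in $t$. Let $d=\max_j\deg c_j/\lambda_j$. As $t\to\infty$, the point $(t^{-d\lambda_j}c_j(t))_j$ tends to some $c\in\mathcal C\setminus\{0\}$, and $Y_j(c)=\lim t^{-d\lambda_j}c_j'(t)=0$.

Among the points $c\in\mathcal C\setminus\{0\}$ with $Y(c)=0$, take one of minimal support. Suppose that two of the $\lambda_j$ on the support are incommensurable. Then there is a $\chi$ for which $\chi(\lambda_j)/\lambda_j$ is nonconstant on the support. After subtracting a multiple of the identity from $\chi$, its minimum there is $0$. Letting $t\to0$ in the scaling gives a point of smaller support, which is absurd. Hence $\lambda_j=N_j\lambda$ on the support, with integers $N_j$ and $\lambda>0$. Substitute $z_j=c_j\zeta^{N_j}$ in the holomorphic parts of \eqref{prof} and of its conjugate. The terms with $Y$ and $G^h$ vanish, and $(\Phi^h,(\bar\Phi)^h)$ becomes a formal breather. This proves the claim.

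By compactness, finitely many $Y^jG_\Lambda^h$, say with $\Lambda\le\Lambda_*$, have no common zero on $\{\max|c_k|=1\}$. Write $z_k=\varrho^{\lambda_k}c_k$ with $c$ in this set. A monomial of frequency $\Lambda$ containing some $\bar z_k$ is $o(\varrho^\Lambda)$. So
$G_\Lambda^{(j)}=\varrho^\Lambda(Y^jG_\Lambda^h(c)+o(1))$ as $(\omega,z)\to(\omega_0,0)$. The right side of \eqref{ND} is therefore $\gtrsim\varrho^{\Lambda_*}\gtrsim|z|^K$ if $K\ge\Lambda_*/\min\lambda_k$.
\end{proof}

\section{Proof of Theorem \ref{thm:crit}}
Fix $K\ge2$ as in Lemma \ref{lem:ND} and let $\Psi=e^{iv\cdot x/2}\Phi(\omega,z)$. By orbital stability and the implicit function theorem there are $C^1$ functions $\gamma,X,\omega,v,z$ of $t$ such that
\begin{gather}
u=e^{i\gamma}(\Psi+f)(t,x-X),\qquad F:=(f,\bar f),\qquad P_dF=0,\notag\\
\sup_t\big(|\omega-\omega_0|+|v|+|z|+\|f\|_{H^1}\big)\lesssim\varepsilon.\label{orb}
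\end{gather}
Let
\[
\fm=(\dot\gamma,\dot X,\dot\omega,\dot v,\dot z)-\big(Z_\gamma+\tfrac12v\cdot Z_X+\tfrac14|v|^2,\ Z_X+v,\ Z_\omega,\ Z_v,\ (Z_j)_j\big).
\]
By \eqref{prof} and Galilean invariance,
\begin{equation}\label{Feq}
iF_t=HF+(\dot\gamma-\omega_0)\sigma_3F+i\dot X\cdot\nabla F-G+\fe_1+\fe_2 .
\end{equation}
Here $\fe_1$ is $\fm$ contracted with the derivatives of the profile in the parameters. For $k=0,1$,
\[
\|\fe_2\|_{W^{k,6/5}}\lesssim\varepsilon(\|f\|_{W^{k,6}}+|G|)+|z|^{K+1}.
\]
Indeed, the terms of $\fe_2$ that depend on $f$ are $O(\varepsilon e^{-\eta r}|f|+e^{-\eta r}|f|^2+|f|^3+|f|^5)$, with the corresponding bound on the gradient, and H\"older's inequality applies. We have $P_dG=0$, and at $\varepsilon=0$ the map $\fm\mapsto P_d\fe_1$ is injective. Applying $P_d$ to \eqref{Feq} gives
\[
|\fm|\lesssim\varepsilon(\|f\|_{L^6}+|G|)+|z|^{K+1},\qquad|\dot\gamma-\omega_0|+|\dot X|\lesssim\varepsilon .
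\]
Fix $T>0$. Norms in time are taken on $[0,T]$ unless we say otherwise, and constants do not depend on $T$. Set
\[
\cM=\|f\|_{L^2_tW^{1,6}_x}+\sum_\Lambda\sum_{j\le K}\|G_\Lambda^{(j)}\|_{L^2_t},\qquad B=\varepsilon+\varepsilon\cM .
\]
By \eqref{ND}, with $\fe=\fe_1+\fe_2$,
\begin{equation}\label{err}
\||z|^{K+1}\|_{L^2_t}+\|\fm\|_{L^2_t}+\|\fe\|_{L^2_tW_x^{1,6/5}}\lesssim B .
\end{equation}

\begin{lemma}\label{lem:41}
We have $\|f\|_{L^2_tW^{1,6}_x}\lesssim B+\sum_\Lambda\|G_\Lambda\|_{L^2_t}$. For every $\nu>0$ and $1\le j\le K$ we have $\|G_\Lambda^{(j)}\|_{L^2_t}\le\nu\|G_\Lambda\|_{L^2_t}+C_\nu B$.
\end{lemma}
\begin{lemma}\label{lem:42}
We have $\sum_\Lambda\|G_\Lambda\|_{L^2_t}\lesssim\varepsilon+o(1)\cM+\sum_\Lambda\|G^{(1)}_\Lambda\|_{L^2_t}$, where $o(1)\to0$ as $\varepsilon\to0$ uniformly in $T$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:41}]
Apply Lemma \ref{lem:Be} to $F$ and then to $\nabla F$. The extra terms $(\nabla\cV)F$ and $P_d\nabla F$ are controlled by $\|f\|_{L^6}$. This gives the first bound.

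The functions $g_j=e^{i\int_0^t\Lambda(\omega)}G_\Lambda^{(j)}$ are $O(\varepsilon)$ and satisfy $i\dot g_j=g_{j+1}+O(|\fm|)$. Let $a_j=\|g_j\|_{L^2_t}+B$. An integration by parts gives $a_j^2\lesssim a_{j-1}a_{j+1}$ for $0<j<K$, and $a_K\lesssim B$ by \eqref{err}. Hence $a_j\lesssim a_0^{1-j/K}B^{j/K}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:42}]
Extend $F$ and $G$ by zero outside $[0,T]$. Let $J=\cV F-G$, so that $\|J\|_{L^2_tL^{2,2}_x}\lesssim\cM$. Let $\mathcal U(t,s)$ be the propagator of $H_0+(\dot\gamma-\omega_0)\sigma_3+i\dot X\cdot\nabla$. It is $e^{-i(t-s)H_0}$ composed with a phase and a translation of size $O(\varepsilon|t-s|)$. By Duhamel's formula, the free Strichartz estimates \cite{KT}, \eqref{orb} and \eqref{err},
\begin{equation}\label{duh}
\Big\|F+i\int_0^t\mathcal U(t,s)J\,ds\Big\|_{L^2_tL^6_x}+\Big\|\int_0^T\mathcal U(0,s)J\,ds\Big\|_{L^2}\lesssim B .
\end{equation}
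The explicit kernel shows that
\[
\|\mathcal U(t,s)-e^{-i(t-s)H_0}\|_{L^{2,2}\to L^{2,-2}}\le k_\varepsilon(t-s),
\]
where $k_\varepsilon(t)\lesssim\la t\ra^{-3/2}$ and $k_\varepsilon(t)\to0$ as $\varepsilon\to0$ for each $t\neq0$. Thus $\|k_\varepsilon\|_{L^1}\to0$. The square of the second norm in \eqref{duh} is $\iint\la\mathcal U(t,s)J(s),J(t)\ra\,ds\,dt$. Hence in both norms we may replace $\mathcal U$ by the flow of $H_0$, if we replace $B$ by $B'=C\varepsilon+o(1)\cM$.

Let $F_+$ and $F_-$ be the retarded and the advanced solutions of $(i\pd_t-H_0)F_\pm=J$ on $\R$. Their difference is a free wave of $L^2$ norm $\lesssim B'$. We have $F_+=0$ for $t<0$ and $F_-=0$ for $t>T$. Therefore $\|F-F_\pm\|_{L^2(\R;L^{2,-2})}\lesssim B'$. Taking Fourier transforms in time, with kernel $e^{i\tau t}$, we get
\[
\widehat F+R_0^\pm(\tau)(\cV\widehat F-\widehat G)=O(B')\quad\text{in }L^2_\tau L^{2,-2}_x .
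\]
Let $I$ be a compact subset of $\{|\tau|>\omega_0\}$. On $I$ we obtain $\widehat F-R^\pm(\tau)\widehat G=O(B')$ for both signs, and so $\cJ(\tau)\widehat G(\tau)=O(B')$.

Choose disjoint intervals $I_\Lambda$ around the finitely many $\Lambda$, so small that for $\tau\in I_\Lambda$ the operator $\cJ(\tau)$ is bounded below on the values of $G_\Lambda$. Then
\[
\|\widehat G_\Lambda\|_{L^2(I_\Lambda)}\lesssim B'+\sum_{\Lambda'\ne\Lambda}\|\widehat G_{\Lambda'}\|_{L^2(\R\setminus I_{\Lambda'})}.
\]
On $(0,T)$ we have $(i\pd_t-\Lambda)G_\Lambda=G_\Lambda^{(1)}+O(\varepsilon|G_\Lambda|+|\fm|)$, and the jumps of $G_\Lambda$ at $0$ and $T$ are $O(\varepsilon)$. Dividing the Fourier transform by $\tau-\Lambda$ gives $\|\widehat G_\Lambda\|_{L^2(\R\setminus I_\Lambda)}\lesssim\|G_\Lambda^{(1)}\|_{L^2_t}+B$. Plancherel's theorem concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
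Take first $\nu$ and then $\varepsilon$ small. The two lemmas give $\cM\lesssim\varepsilon$ uniformly in $T$. By \eqref{ND}, $z\in L^{2K}(0,\infty)$. Since $\dot z$ is bounded, $z(t)\to0$. By \eqref{Feq}, $\tilde f=e^{i\gamma}f(t,x-X)$ satisfies $(i\pd_t+\Delta)\tilde f\in L^2(0,\infty;W^{1,6/5})$. So $e^{-it\Delta}\tilde f$ tends in $H^1$ to some $u_+$, with $\|u_+\|_{H^1}\lesssim\varepsilon$. Conservation of mass gives
$\|u_0\|_{L^2}^2=\|\phi_{\omega(t)}\|_{L^2}^2+\|u_+\|_{L^2}^2+o(1)$.
By (H2), $\omega(t)$ converges. Conservation of momentum shows in the same way that $v(t)$ converges. This proves \eqref{AS}.
\end{proof}

\section{Normal form expansions at large ground states}
From now on $\beta(s)=4s-3s^2$. We use the following results of \cite[Theorems 2 and 4]{LRN} and \cite[Proposition 2.4]{KOPV}. The ground state $\phi=\phi_\omega$ is unique, radially decreasing and analytic in $\omega\in(0,1)$. It is smaller than the largest root $\phi_*$ of $\beta(\phi_*^2)=\omega$, and (H2) holds for $\omega$ near $1$. Define $R$ by $\phi(R)^2=1/2$, and let $y=r-R$. As $\omega\to1$ we have $R\to\infty$ and
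\[
\|\phi-Q(y)\|_{L^\infty}\to0,\qquad Q(y)=(1+e^{2y})^{-1/2}.
\]
Note that $\int|Q'|Q\,dy=\frac12$ and $\int Q'^2dy=\frac14$. Near $y=0$ the operators $L_\pm$ tend to one dimensional operators $\mathcal L_\pm\ge0$ with $\mathcal L_-Q=\mathcal L_+Q'=0$. The bounded solutions of $\mathcal L_+w=0$ are the multiples of $Q'$. As $y\to-\infty$, the potentials of $\mathcal L_+$ and $\mathcal L_-$ tend to $4$ and $0$.

Put $\psi=-\pd_r\phi$, $y_\pm=\max(\pm y,0)$ and $\cS=R\pd_R+r\pd_r$. Let $\chi$ be a smooth function of $r/R$ equal to $0$ for $r\le R/4$ and to $1$ for $r\ge R/2$.

\begin{lemma}\label{lem:gs}
The following hold uniformly for $\omega$ near $1$.
\begin{itemize}
\item[(i)] $\phi\asymp(R/r)e^{-\sqrt\omega y}$ for $y\ge0$, $|\phi-\phi_*|\lesssim e^{y}$ for $y\le0$, and $|\pd_r^k\phi|\lesssim_k\phi e^{-y_-}$ for $k\ge1$.
\item[(ii)] Fix $0<\eta\le1/4$ and $L$. If $w$ has degree $\le L$ and vanishes for $r=R$ and at infinity, then
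\[
\sup\frac{|w|+|\nabla w|}{\phi e^{\eta y_+}}\lesssim\sup\frac{|L_+w|}{\phi e^{\eta y_+}} .
\]
\item[(iii)] $R$ can be used as a parameter, and $\dot\omega:=d\omega/dR=R^{-2}(1+o(1))$. The function $(\pd_R+\chi\pd_r)\phi$ and its gradient are $O(R^{-2}\phi e^{y_+/4})$. For $y\le0$ we have $|\cS(\phi-\phi_*)|+|\nabla\cS\phi|\lesssim e^y$.
\end{itemize}
\end{lemma}
The proof is in the Appendix.

Fix integers $D\ge0$ and $N_0\ge1$. For $0<\lambda<\omega$ and $K\ge N_0$, a \emph{$K$-jet} is a solution of \eqref{FB} modulo $\zeta^{K+1}$ with the following properties. The coefficients $(U_N,V_N)\in H^2$ are not all zero and have degree $\le DN$. Moreover
\begin{equation}\label{notail}
V_N\ (1\le N\le K)\ \text{ and }\ U_N\ (N_0\le N\le K)\ \text{ belong to }e^{-\eta\la x\ra}H^2
\end{equation}
for every $\eta<\sqrt\omega$. Each nonlinear term in \eqref{FB} contains a factor $V$. So, by induction on $N$ and ODE asymptotics, it suffices to have \eqref{notail} for one $\eta\in(\sqrt{\omega-\lambda},\sqrt\omega)$. When $N\lambda<\omega$, the condition on $U_N$ says that it has no tail of size $e^{-\sqrt{\omega-N\lambda}\,r}/r$.

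\begin{proposition}\label{prop:nojet}
Consider a sequence $R\to\infty$ and numbers $\lambda=\lambda(R)$ with $R^{-3/2}\lesssim\lambda\lesssim R^{-1}$. There is a $K\ge N_0$ such that for infinitely many $R$ in the sequence there is no $K$-jet. If $N_0=1$ one can take $K=1$.
\end{proposition}

Let $P(\rho)=2\rho^3-2\rho^2$ be the pressure. Passing to a subsequence, we may assume that
\[
\lambda R/2\to p\in[0,\infty),\qquad\lambda^2R^3\to\sigma\in(0,\infty].
\]
If $p>0$, define $y_R=o(R)$ by $\lambda R\,(2P'(\phi_*^2))^{-1/2}=p(1+y_R/R)$, and assume that $y_R$ has a limit in $[-\infty,\infty]$. Let $j_L$ be the spherical Bessel functions, and let
\[
I(q_1,q_2)=\int_0^1\sin((q_1+q_2)s)\sin(q_1s)\sin(q_2s)\,\frac{ds}s .
\]

\begin{lemma}\label{lem:bes}
Let $p>0$ and $j_L(Np)=j_{L'}(N'p)=0$, with integers $N,N'\ge1$. Then $L=L'$. If $L\ge1$, then also $N=N'$.
\end{lemma}
\begin{lemma}\label{lem:lim}
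Suppose that $K$-jets exist for all large $R$ in the sequence. Then there is $h=\sum_{N=1}^Kh_N\zeta^N\ne0$, with $h_N$ a function on $S^2$ of degree $\le DN$, such that:
\begin{itemize}
\item[(a)] $[e^h]_N=0$ for $N_0\le N\le K$.
\item[(b)] If $h_N$ has a nonzero component of degree $L$, then $j_L(Np)=0$ when $p>0$, and $\sigma N^2=L(L-1)(L+2)$ when $p=0$.
\item[(c)] If $0<p\in\pi\Q$, then the $h_N$ are constants. There is a number $Y$, independent of $K$, such that for $N\le K$ with $q=Np\in\pi\Z$,
\begin{equation}\label{rec}
(1+Yq^2)h_N=\sum_{0<j<N}\big(6qq_1q_2I(q_1,q_2)+q_1q_2-q^2\big)h_jh_{N-j},
\end{equation}
where $q_1=jp$ and $q_2=(N-j)p$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:bes}]
We have $tj_L(t)=\operatorname{Re}(e^{it}p_L(t))$, where $p_L$ is a polynomial of degree $L$ in $1/t$ with coefficients in $\Q(i)$. The Wronskian identity gives $\frac d{dt}\arg(e^{it}p_L)=|p_L|^{-2}$. At a zero $t>0$ of $j_L$ we have $e^{2it}=r_L(t):=-\bar p_L(t)/p_L(t)$. By the Hermite--Lindemann theorem, $p$ is transcendental. Hence the relation $r_L(Nt)^{N'}=r_{L'}(N't)^N$, which holds at $t=p$, is an identity. Its logarithmic derivative gives $|p_L(Nt)|=|p_{L'}(N't)|$ for $t>0$. Now let $t\to0$.
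\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lim}]
All series are taken modulo $\zeta^{K+1}$, and estimates on series are meant coefficient by coefficient. Let $\pd=\lambda\zeta\pd_\zeta$. Write $U=Ae^S$ and $V=Ae^{-S}$, with $A_0=\phi$ and $S_0=0$, and let $\rho=A^2$. Then \eqref{FB} becomes
\begin{gather}
\Delta A-\omega A+\beta(A^2)A+A\mu=0,\qquad\mu:=\pd S+\nabla S\cdot\nabla S,\label{B}\\
\pd\rho+2\operatorname{div}(\rho\nabla S)=0 .\label{C}
\end{gather}
There is a unique series $\fh$ on $S^2$, without constant term, such that
\[
A=\phi_\fh+w,\qquad\phi_\fh:=\phi(r-\chi\fh),\qquad w=0\ \text{ for }r=R.
\]
The coefficients of $\zeta^N$ in all these series have degree $\le DN$. The $S_N$ cannot all vanish in $\{r\le R\}$, since the first nonzero $(U_N,V_N)$ solves \eqref{eig}, with $N\lambda$ in place of $\lambda$, and has $b=2\phi S_N$. After rescaling $\zeta$ we may therefore assume
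\begin{equation}\label{norm}
\max_N\Big(\|\fh_N\|_{L^\infty}+(\lambda R)^{-1}\sup_{r\le R}|S_N|\Big)^{1/N}=1 .
\end{equation}
Put $\delta=\lambda^2R+R^{-2}\lesssim R^{-1}$ and $m_N=e^{Ny_+/4K}$. For large $R$, the functions $S_N$, $w_N/\phi$ and their gradients grow more slowly than $m_N$ as $r\to\infty$, because $K\lambda\to0$.

Let $E_\fh=\Delta\phi_\fh-\omega\phi_\fh+\beta(\phi_\fh^2)\phi_\fh$. It is exponentially small for $r\le R/2$. For $r\ge R/2$, with $\psi_\fh=\psi(r-\fh)$,
\begin{equation}\label{Eh}
E_\fh=r^{-2}\big(\psi_\fh\,(2+\Delta_{S^2})\fh-\pd_r\psi_\fh\,\nabla_{S^2}\fh\cdot\nabla_{S^2}\fh\big)+O(R^{-3}\phi e^{-y_-}).
\end{equation}
Writing $V_+(A)=\omega-12A^2+15A^4$, equation \eqref{B} reads
\begin{equation}\label{weq}
(-\Delta+V_+(\phi_\fh))w=E_\fh+A\mu+O(w^2).
\end{equation}
Integrating \eqref{C} along rays gives
\begin{equation}\label{ray}
2r^2\rho\,\pd_rS=\int_r^\infty\big(t^2\pd\rho+2\operatorname{div}_{S^2}(\rho\nabla_{S^2}S)\big)\,dt .
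\end{equation}

\emph{Step 1: bounds.} We prove by induction that
\begin{equation}\label{bds}
|\nabla S_N|\lesssim\lambda m_N,\qquad|w_N|+|\nabla w_N|\lesssim\delta\phi m_N .
\end{equation}
Let $\Gamma=\sup|\nabla S_N|/m_N$. By \eqref{norm}, $|S_N|\lesssim(\lambda R+\Gamma)m_N$, and so $|\mu_N|\lesssim(\delta+\lambda\Gamma)m_N$. Lemma \ref{lem:gs}(ii) and \eqref{weq} give $|w_N|+|\nabla w_N|\lesssim(\delta+\lambda\Gamma)\phi m_N$.

For $r\le R/2$ write \eqref{C} as $\Delta S=-(\pd A+2\nabla A\cdot\nabla S)/A$. This gives $|\Delta S_N|\lesssim\lambda\delta+\lambda^2\Gamma$. By the interior gradient estimate, $|\nabla S_N|\lesssim\lambda+R\lambda^2\Gamma$ for $r\le R/4$.

For $r\ge R/4$ we use \eqref{ray} and $|\rho_N|\lesssim\phi^2m_N(e^{-y_-}+\delta+\lambda\Gamma)$. We obtain $|\pd_rS_N|\lesssim(\lambda+R\lambda^2\Gamma+\Gamma/R)m_N$. The tangential gradient is $O(|S_N|/r)$ and obeys the same bound. Hence $\Gamma\lesssim\lambda+o(1)\Gamma$, which proves \eqref{bds}.

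\emph{Step 2: the linear limit.} Along a subsequence, $\fh_N\to h_N$ and $S_N(Rs)/(\lambda R)\to\Sigma_N(s)$ uniformly for $|s|\le1$. By \eqref{norm}, $(h,\Sigma)\ne0$. Let $\kappa=\lim\lambda^2R/\delta=\sigma/(1+\sigma)\in(0,1]$.

For $|s|<1$, any limit of $\delta^{-1}w_N(Rs+\cdot)$ is a bounded solution in $\R^3$ of $(-\Delta+4)w=\kappa N\Sigma_N(s)$, hence is constant. So
\begin{equation}\label{wlim}
\delta^{-1}w_N(Rs)\to\kappa N\Sigma_N(s)/4,\qquad\delta^{-1}(\nabla w_N)(Rs)\to0 .
\end{equation}
There, \eqref{C} gives $\Delta S_N=-N\lambda w_N+o(\lambda\delta)$. Thus the convergence to $\Sigma_N$ holds in $C^1_{loc}(|s|<1)$, and
\begin{equation}\label{helm}
\Delta\Sigma_N+(Np)^2\Sigma_N=0 .
\end{equation}

Next use \eqref{ray} at $r=R|s|$, with $1/2<|s|<1$. Since $\int_r^\infty t^2[\phi_\fh^2]_Ndt=R^2(\fh_N+o(1))$, we find $2|s|^2\pd_{|s|}\Sigma_N=Nh_N+O(1-|s|)$.

Finally, multiply \eqref{weq} by $\psi_\fh$ and integrate along rays over $r\ge R/2$. The left side gives $O(\delta/R)$, because $(\pd_r^2-V_+(\phi_\fh))\psi_\fh=O(R^{-1}\phi e^{-y_-})$. The term $E_\fh$ gives $\frac14R^{-2}((2+\Delta_{S^2})\fh+o(1))$ by \eqref{Eh}. The term $A\mu$ gives $\frac12\pd S|_{r=R}+o(\delta)$ by \eqref{bds}. Altogether, on $|s|=1$,
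\begin{equation}\label{bc}
2\pd_{|s|}\Sigma_N=Nh_N,\qquad2\kappa N\Sigma_N+(1-\kappa)(2+\Delta_{S^2})h_N=0 .
\end{equation}
If $p>0$ then $\kappa=1$, so $\Sigma_N=0$ on the sphere. If $p=0$ then $\Sigma_N$ is harmonic, and a nonzero component of degree $L$ forces $\kappa N^2=(1-\kappa)L(L-1)(L+2)$. In both cases (b) follows, and $h_N=0$ implies $\Sigma_N=0$. In particular $h\ne0$.

\emph{Step 3: the tail.} In both cases $S_N\to0$ for bounded $y$. So $U\to Q(y-h)$ locally uniformly in $y$. By \eqref{bds}, for $y\ge0$,
\[
(\Delta-\omega+N\lambda)U_N=-[\beta(UV)U]_N=O(\phi^3m_N)=O(e^{-2y}).
\]
If $N\ge N_0$, then \eqref{notail} shows that in each sector $U_N$ is given by variation of constants from $r=\infty$, with no homogeneous term. Hence $U_N=O(e^{-2y})$ uniformly in $R$, and $[Q(y-h)]_N=O(e^{-2y})$. Since $Q(y-h)=e^{-y}e^h+O(e^{-3y})$, we get (a).

\emph{Step 4: the next order for radial sound waves.} Let $0<p\in\pi\Q$. By (b) and Lemma \ref{lem:bes}, $h_N$ is a constant and vanishes unless $q=Np\in\pi\Z$. For such $N$ let $e_N=\cos q=\pm1$, and put $g_q(s)=\sin(qs)/s$. By \eqref{wlim}--\eqref{bc}, for $|s|<1$,
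\begin{equation}\label{rad}
S_N(Rs)\to e_Nh_Ng_q(|s|),\qquad2Rw_N(Rs)\to qe_Nh_Ng_q(|s|).
\end{equation}
Moreover $Rw\to0$ in $C^1$ for bounded $y$. Indeed $R\mu\to0$ there. So by induction on $N$ and \eqref{weq}, any limit of $Rw_N$ is a bounded solution of $\mathcal L_+w=0$ that vanishes at $y=0$.

The virial identity is an algebraic consequence of \eqref{FB}. For a smooth weight $g$ it reads
\[
-\pd^2\!\int g\rho=4\int\nabla^2g:(\nabla A\otimes\nabla A-\rho\nabla S\otimes\nabla S)-\int\rho\Delta^2g+2\int P(\rho)\Delta g .
\]
Fix $N$ with $q=Np\in\pi\Z$. Define $k>0$ by $(N\lambda)^2=k^4+2k^2P'(\phi_*^2)$, so that $kR=q(1+y_R/R)+O(R^{-2})$. Take $g=g_{kR}(r/R)$, for which $\Delta g=-k^2g$. Let
$\Pi(\rho)=P(\rho)-P(\phi_*^2)-P'(\phi_*^2)(\rho-\phi_*^2)$.
The coefficient of $\zeta^N$ in the identity becomes
\begin{equation}\label{vir}
2\int\nabla^2g:[\nabla A\otimes\nabla A]_N-2\int\nabla^2g:[\rho\nabla S\otimes\nabla S]_N=k^2\int g\,[\Pi(\rho)]_N .
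\end{equation}
We multiply by $R/4\pi$ and compute the limits of the three terms. A bar denotes the mean over $S^2$.

In the first term the tangential derivatives contribute $O(R^{-1})$. The terms containing $\pd_rw$ tend to zero by dominated convergence, since $R\nabla w\to0$ both inside the drop and near $y=0$. What remains is the mean of
\[
2R\int r^2g''\,[\psi(r-\fh)^2]_N\,dr=2R\int\psi^2\,[(r^2g'')(r+\fh)]_N\,dr+o(1).
\]
Since $(s^2g_q'')'(1)=(2-q^2)qe_N$, the limit is $\frac12(2-q^2)qe_Nh_N$.

By \eqref{rad} the second term tends to $-2e_N\sum h_jh_{N-j}\int_0^1g_q''g_{q_1}'g_{q_2}'s^2ds$. To evaluate this integral over the unit ball, use
\[
2\nabla^2g:\nabla f_1\otimes\nabla f_2=\nabla f_1\cdot\nabla(\nabla g\cdot\nabla f_2)+\nabla f_2\cdot\nabla(\nabla g\cdot\nabla f_1)-\nabla g\cdot\nabla(\nabla f_1\cdot\nabla f_2).
\]
Integrating by parts, with the Helmholtz equations and $q=q_1+q_2$, we get
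\[
2\int_0^1g_q''g_{q_1}'g_{q_2}'s^2ds=qq_1q_2+2q^2q_1q_2I(q_1,q_2).
\]

In the third term expand $\Pi$ at $\phi_\fh^2$. The part linear in $w$ tends to zero, because $\Pi'(\phi_\fh^2)\phi_\fh$ is localized near $y=0$, where $Rw\to0$. As $P''(1)=8$, the quadratic part tends by \eqref{rad} to
\[
4q^2e_N\sum q_1q_2I(q_1,q_2)h_jh_{N-j}.
\]
For the part $\Pi(\phi_\fh^2)$, let $Z$ be a primitive of $r^2g=Rr\sin kr$. Up to an exponentially small error,
\[
\int r^2g\,[\Pi(\phi_\fh^2)]_Ndr=-\int[Z(r+\fh)]_N\,\pd_r\Pi(\phi^2)\,dr .
\]
The function $\pd_r\Pi(\phi^2)$ decays exponentially in $|y|$ and has integral $2+o(1)$. For bounded $y$ we have $Z''=R(qe_N+o(1))$, and the higher derivatives of $Z$ are bounded. So this part contributes
\[
-(q^2+o(1))\,\bar\fh_N\int r\sin(kr)\,\pd_r\Pi(\phi^2)\,dr-q^3e_N[h^2]_N+o(1).
\]
The last integral equals $qe_N(2y_R(1+o(1))+c_0+o(1))$, where $c_0=\lim\int y\,\pd_r\Pi(\phi^2)\,dr$.

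If $|y_R|\to\infty$, then \eqref{vir} forces $h_N=0$ for every $N$, which is false. So $y_R$ has a finite limit $y_\infty$. Dividing \eqref{vir} by $qe_N$ gives \eqref{rec} with $Y=2y_\infty+c_0-\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nojet}]
If $N_0=K=1$, Lemma \ref{lem:lim}(a) contradicts $h\ne0$. In general, suppose that for each $K\ge N_0$ there are $K$-jets for all large $R$. By (a), $h=\log\mathcal P$ modulo $\zeta^{K+1}$, for a polynomial $\mathcal P=1+\sum_{0<N<N_0}\mathcal P_N\zeta^N\ne1$ whose coefficients have degree $\le DN$. Conditions (b) and (c) are closed and are invariant under scalings of $\zeta$. We normalize $\max_N\|\mathcal P_N\|^{1/N}=1$ and let $K\to\infty$. By compactness we obtain $\mathcal P\ne1$ such that $h=\log\mathcal P$ satisfies (b) and (c) for all $N$.

Suppose first that $p=0$ or $p\notin\pi\Q$. Then $h_N=0$ outside a set of density zero. Indeed, if $p=0$ there are $O(M^{2/3})$ admissible $N\le M$. If $p\notin\pi\Q$ there is at most one, by Lemma \ref{lem:bes}. From $\mathcal P'=\mathcal Ph'$ we get
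\[
Nh_N=-\sum_{0<j<N_0}(N-j)\mathcal P_jh_{N-j}\qquad(N\ge N_0).
\]
There are arbitrarily long runs of vanishing $h_N$, so $h$ is a polynomial. As $e^h$ is also a polynomial, $h=0$. This is a contradiction.

Now let $0<p\in\pi\Q$, and let $a$ be the least positive integer with $ap\in\pi\Z$. Then $\mathcal P=\prod_w(1-w\zeta^a)^{m_w}$, with distinct complex numbers $w$ and integers $m_w\ge1$. By scaling we may assume $\max|w|=1$. The numbers $t_\nu:=\nu h_{a\nu}=-\sum m_ww^\nu$ are bounded. For $q_1=iap$ and $q_2=(\nu-i)ap$,
\[
I(q_1,q_2)=\frac14\int_0^1\frac{\sin2q_1s+\sin2q_2s-\sin2qs}s\,ds=\frac\pi8+O\Big(\frac1i+\frac1{\nu-i}\Big).
\]
Take $N=a\nu$ in \eqref{rec}. All the terms other than the one with $I$ are $O(\nu\log\nu)$. Therefore $\sum_{0<i<\nu}t_it_{\nu-i}=O(\log\nu)$. On the other hand this sum equals $\nu\sum m_w^2w^\nu+O(1)$. Hence $\sum_{|w|=1}m_w^2w^\nu\to0$. This is impossible, since the mean square of this sequence is $\sum_{|w|=1}m_w^4>0$.
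\end{proof}

\section{Proof of Theorem \ref{thm:main}}
We first describe the spectrum of $H_\omega$ for large $R$. We work in a sector $\ell$, with real radial factors and with the measure $d\nu=R^{-2}r^2dr$. Gradients include the centrifugal term. In this sector $L_+\psi=(n_\ell-2)\psi/r^2$. Write $a=c\psi+w$ with $\int w\psi\,dr=0$. Then
\begin{equation}\label{split}
\la L_+a,a\ra=\la L_+w,w\ra+E_c,\qquad E_c=(n_\ell-2)c^2R^{-2}\!\int\psi^2dr,
\end{equation}
and $\la L_+w,w\ra\gtrsim\|w\|^2+\|\nabla w\|^2$. The last bound follows from the spectral gap of $\mathcal L_+$ applied to $rw/R$, since $R\psi/r\to-Q'$ in $L^2(dr)$. In particular $L_+\ge0$ for $\ell\ge1$, and $L_+\ge-CR^{-2}$ for $\ell=0$.

\begin{lemma}\label{lem:low}
Let $R$ be large, and let $(a,b)$ be an eigenfunction of \eqref{eig} with $0<\lambda<\omega$. Normalize it so that $\la L_+a,a\ra=\la L_-b,b\ra=\lambda\la a,b\ra=1$. Then
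\[
\|w\|+\|\nabla w\|\lesssim1,\quad-C/R\le E_c\le1,\quad(1+n_\ell)c^2\lesssim R^2,\quad\lambda\gtrsim R^{-3/2}.
\]
\end{lemma}
\begin{proof}
The normalization is possible because $L_-\ge0$ has kernel $\R\phi$. By \eqref{eig}, $\la a,\phi\ra=0$ if $\ell=0$, and $\la a,r\phi\ra=0$ if $\ell=1$. In both cases $|c|\lesssim\sqrt R\|w\|$. The first three bounds now follow from \eqref{split}.

Write $b=\phi\theta=d\phi+b_1$ with $d=\theta(R)$. We have
\begin{equation}\label{theta}
\int\phi^2(\theta'^2+n_\ell\theta^2/r^2)\,d\nu=1 .
\end{equation}
Hence $|\theta-d|^2\lesssim R|y|/r$ for $y\le0$. By the Poincar\'e and Hardy inequalities, $\|b_1\|\lesssim R$ and $|\la b_1,\psi\ra|\lesssim1$. If $\ell\ge1$ then also $d^2\lesssim R$. Since $\la a,\phi\ra$ vanishes for $\ell=0$ and is $O(R)$ in any case, $\la a,b\ra=d\la a,\phi\ra+\la a,b_1\ra\lesssim R^{3/2}$.
\end{proof}

For $\lambda>0$, the system \eqref{eig} has in each sector a \emph{fast} solution on $r>0$, unique up to a factor, with $rV\sim e^{-\sqrt{\omega+\lambda}\,r}$ and $U=o(V)$ as $r\to\infty$. Sign arguments for such solutions are used in \cite{CGP,LY}.

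\begin{lemma}\label{lem:fast}
For large $R$, no fast solution is regular at the origin. Consequently $H_\omega$ has no eigenvalue in $(\omega,\infty)$, and in each sector the eigenvalues in $(0,\omega)$ and the threshold states (eigenfunctions or resonances) are simple.
\end{lemma}
\begin{proof}
An eigenfunction with $\lambda>\omega$ is fast. For $\lambda\le\omega$ the solutions that are $O(1/r)$ at infinity form a plane which contains the fast one. So it suffices to prove the first claim.

Suppose that a fast solution is regular. Let $f=ra$ and $g=-rb$, and view $L_\pm$ as operators in $L^2(dr)$. Then $L_+f=-\lambda g$ and $L_-g=-\lambda f$. Let $(r_0,\infty)$ be the maximal interval on which $f,g>0$, and take all integrals over it. If $g(r_0)=0$, then $0\le\la L_-g,g\ra=-\lambda\la f,g\ra<0$. So $f(r_0)=0$ and $\la L_+f,f\ra=-\lambda\la f,g\ra<0$. This forces $\ell=0$, and
\[
\lambda\la f,g\ra\lesssim R^{-2}\|f\|^2,\qquad\|f'\|\lesssim\|f\| .
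\]
With $\varphi=r\phi$ we have
\[
g(r)=\lambda\int_r^\infty k(r,s)f(s)\,ds,\qquad k(r,s)=\varphi(r)\varphi(s)\int_r^s\varphi^{-2}>0 .
\]
Since $V_-$ is bounded, $k\ge(s-r)/2$ for small $s-r$. Also $\la f,f(\cdot+t)\ra\ge\|f\|^2/2$ for small $t>0$. Hence $\la f,g\ra\gtrsim\lambda\|f\|^2$, and $\lambda\lesssim R^{-1}$. By Lemma \ref{lem:low}, $\lambda\gtrsim R^{-3/2}$. The solution is a $1$-jet with $N_0=1$ and $D=0$. By Proposition \ref{prop:nojet}, this cannot happen along a sequence $R\to\infty$.
\end{proof}

For $0<\tau\le1$ consider, in the sector $\ell$, the form
\[
\cQ_{R,\tau}(a,b)=\la L_+a,a\ra+\la L_-b,b\ra-2\tau\omega\la a,b\ra .
\]
Its domain is $H^1\times H^1$ if $\tau<1$, and $\{a+b\in\dot H^1,\ a-b\in H^1\}$ if $\tau=1$. It is a compact perturbation of a coercive form and is analytic in $R$. Its null vectors are the eigenfunctions with $\lambda=\tau\omega$ or, for $\tau=1$, the threshold states. Derivatives in $R$ are taken with the measure $d\nu$ frozen.

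\begin{lemma}\label{lem:mono}
There is $R_1$ such that for $R>R_1$, for all $\ell$ and $\tau$, and for every null vector $(a,b)\ne0$, we have $(\pd_R\cQ_{R,\tau})(a,b)<0$.
\end{lemma}
The proof is in the Appendix. Fix $\omega_1$ so that (H2) and Lemmas \ref{lem:gs} and \ref{lem:low}--\ref{lem:mono} hold on $(\omega_1,1)$.

\begin{lemma}\label{lem:branch}
(H3) fails for at most countably many $\omega\in(\omega_1,1)$. The eigenvalues in $(0,\omega)$ lie on countably many analytic branches $\lambda_*(\omega)$, each defined on an interval $(\omega',1)$. Along a branch, $\lambda_*/\omega$ is decreasing and $R^{-3/2}\lesssim\lambda_*\lesssim R^{-1}$.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:fast} and \ref{lem:mono}, the null vectors of $\cQ_{R,1}$ are simple and cross zero transversally. So in each sector they occur for isolated values of $R$.

For $\tau<1$ we have $\pd_\tau\cQ=-2\omega\la a,b\ra<0$ on a null vector. By the implicit function theorem, the eigenvalue continues analytically, with $d\tau/dR<0$. It cannot reach $0$, by Lemma \ref{lem:low}. So it continues up to $\omega=1$.

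The Morse index of $\cQ_{R,\lambda_*/\omega}$ is constant along a branch, because the nullity is constant. Let $b=b_0(r/R)$, with $b_0$ in a fixed $k$-dimensional subspace of $C_0^\infty(\frac14,\frac12)$, and let $a=\lambda_*b/8$. Then $\cQ\le(C_kR^{-2}-\lambda_*^2/8)\|b\|^2$. For $k$ larger than the index this gives $\lambda_*\lesssim R^{-1}$.
\end{proof}

\begin{lemma}\label{lem:cont}
Fix a branch $\lambda_*$ and integers $a\ge1$, $D\ge0$, $N_0\ge1$. Let $\lambda=\lambda_*/a$, and let $\mathcal I$ be the set of $\omega$ in the domain of $\lambda_*$ with $(N_0-1)\lambda<\omega$. There is $K\ge N_0$ such that $K$-jets exist only for a discrete set of $\omega\in\mathcal I$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:branch}, $\mathcal I$ is an interval with right endpoint $1$. Fix $K$ and $\bar\omega\in\mathcal I$. Choose $\eta$ with $\sqrt{\omega-\lambda}<\eta<\sqrt\omega$ for $\omega$ near $\bar\omega$. We work with functions of degree $\le DN$. Let
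\[
\mathcal X_N=H^2\times e^{-\eta\la x\ra}H^2\quad(N<N_0),\qquad\mathcal X_N=(e^{-\eta\la x\ra}H^2)^2\quad(N\ge N_0),
\]
and let $\mathcal Y_N$ be the same spaces with $L^2$ in place of $H^2$. The operators $H_\omega-N\lambda(\omega)\colon\mathcal X_N\to\mathcal Y_N$ are analytic in $\omega$. They are Fredholm, because in each sector the weights avoid the real parts of the characteristic exponents $\pm\sqrt{\omega\mp N\lambda}$. The equations for a $K$-jet are
\[
(H_\omega-N\lambda)(U_N,V_N)=\mathcal F_N,\qquad1\le N\le K.
\]
Here $\mathcal F_N$ is a polynomial of weight $N$ in the earlier coefficients. It is analytic in $\omega$, and it takes values in $\mathcal Y_N$ since each of its terms contains a factor $V_j$ or $\phi$.

Apply the Lyapunov--Schmidt reduction successively for $N=1,\dots,K$. The jets correspond to the nonzero solutions $(c_1,\dots,c_K)$, with $c_N\in\ker(H_{\bar\omega}-N\lambda(\bar\omega))$, of finitely many polynomial equations. Their coefficients are analytic in $\omega$, and they are homogeneous when $c_N$ has weight $N$. Replacing each coordinate of $c_N$ by an $N$-th power makes them homogeneous in the usual sense. By elimination theory, a nonzero solution exists if and only if certain polynomials in the coefficients vanish.

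So the set of $\omega$ with a $K$-jet is locally the common zero set of analytic functions. As $\mathcal I$ is connected, this set is either discrete or all of $\mathcal I$. By Proposition \ref{prop:nojet}, for some $K$ it is not all of $\mathcal I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Remove from $(\omega_1,1)$ the following countable sets:
\begin{itemize}
\item the points where (H3) fails;
\item the zeros of $\sum m_j\lambda_j-\omega$, and the zeros of $\sum m_j\lambda_j$ when it is not identically zero, for all finite families of branches $\lambda_j$ and integers $m_j$;
\item the discrete sets of Lemma \ref{lem:cont}, for all $\lambda_*,a,D,N_0$.
\end{itemize}
Note that $\sum m_j\lambda_j-\omega$ is not identically zero, as it tends to $-1$ when $\omega\to1$. Let $\omega_0$ be one of the remaining points. Then (H1)--(H4) hold.

Suppose that there is a formal breather at $\omega_0$, and let $(U_a,V_a)$ be its first nonzero coefficient. This is an eigenfunction, so $a\lambda=\lambda_*(\omega_0)<\omega_0$ for some branch $\lambda_*$. Let $N_0>a$ be the least integer with $N_0\lambda\ge\omega_0$. Let $D$ be the largest $\ell$ whose sector contains a positive eigenvalue. By induction $(U_N,V_N)$ has degree $\le DN$, since any higher component would be an eigenfunction.

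For $N\ge N_0$ the free equation $(-\Delta+\omega_0-N\lambda)U=0$ has no exponentially decaying solution at infinity in any sector. Each nonlinear term contains a factor $V$, so induction on $N$ gives \eqref{notail}. Thus $K$-jets exist at $\omega_0$ for all $K\ge N_0$, contrary to the choice of $\omega_0$. Hence (H5) holds, and Theorem \ref{thm:crit} applies.

Finally, the asymptotically stable frequencies form an open set. Indeed, \eqref{AS} holds for all data near $\phi_\omega$ if $\omega$ is close to such a frequency, and the bounds on $\omega_+,v_+,u_+$ follow from the orbital stability of $\phi_\omega$. So the complement $\mathcal E$ is closed and countable.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:gs}]
Fix a large $M$.

(i) For $y\le-M$, the function $\phi_*-\phi$ solves $(-\Delta+c(x))v=0$ with $c\ge7/2$. Compare it with the supersolution $e^{-R}\cosh r$. For $y\ge M$ we have $(r\phi)''=(\omega-\beta(\phi^2))r\phi$ with $\beta(\phi^2)$ small. This gives exponential decay first, and then the stated asymptotics. The derivatives are bounded by elliptic estimates.

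(ii) The weight $\phi e^{\eta y_+}$ satisfies $L_+(\phi e^{\eta y_+})\gtrsim\phi e^{\eta y_+}$ for $y\ge M$, and $L_+1\gtrsim1$ for $y\le-M$. By the maximum principle it suffices to bound $w$ on $|y|\le M$. If the bound failed, a normalized sequence would converge, along some ray, to a nonzero bounded solution of $\mathcal L_+w=0$ with $w(0)=0$. This is impossible, as $Q'(0)\ne0$. Interior estimates give the gradient.

(iii) Let $R'=dR/d\omega$ and $w=\pd_\omega\phi+R'\chi\pd_r\phi$. Then $w(R)=0$ and
\[
L_+w=-\phi+R'\big(2\chi\psi/r^2+O(e^{-R/2})1_{r\le R/2}\big).
\]
By (ii), $|w|+|\nabla w|\lesssim(1+|R'|R^{-2})\phi e^{y_+/4}$. Pair the equation with $\psi$, using $L_+\psi=-2\psi/r^2$. This gives
\[
R'(\tfrac12+o(1))-R^2(\tfrac12+o(1))=O(1+|R'|R^{-2}).
\]
So $R'=R^2(1+o(1))$, and the bound on $w/R'$ follows. Finally $L_+\cS\phi=-2\Delta\phi-R\dot\omega\phi$. Hence $L_+\cS(\phi-\phi_*)=O(e^y)$ for $y\le0$, and we compare with $e^{-R}\cosh r$ again.
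\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mono}]
Let $\lambda=\tau\omega$, $W_\pm=V_\pm-\omega$, and $\mathcal N=\|\nabla a\|^2+\|\nabla b\|^2$. For a pair of functions $F_\pm$ write $\{F\}=\int(F_+a^2+F_-b^2)\,d\nu$. Since $\cQ(a,b)=0$,
\begin{equation}\label{A1}
\pd_R\cQ=-\frac{\dot\omega}\omega\mathcal N+\Big\{\pd_RW-\frac{\dot\omega}\omega W\Big\}.
\end{equation}
Multiplying \eqref{eig} by $r\pd_r(a,b)$ and, when $\ell\ge1$, by $(\pd_r+1/r)(a,b)$, we get
\begin{equation}\label{A2}
\{r\pd_rW\}=2\mathcal N,\qquad\{\pd_rW\}=2n_\ell\{r^{-3}\}.
\end{equation}
By Lemma \ref{lem:gs}, $|(\pd_R+\pd_r)W_\pm|+\dot\omega|W_\pm|\lesssim R^{-2}e^{-y_+}\lesssim Rr^{-3}$. So \eqref{A1} and the second identity in \eqref{A2} prove the lemma when $n_\ell\ge C_0R$, for a large constant $C_0$.

Suppose now that the lemma fails along a sequence with $R\to\infty$, $n_\ell\le C_0R$ and $\lambda\to\lambda_\infty\in[0,1]$.

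\emph{Case $\lambda_\infty>0$.} By \eqref{A1}, \eqref{A2} and Lemma \ref{lem:gs},
\[
0\le R\pd_R\cQ\le-2\mathcal N+C\{R^{-1}1_{y<0}+e^{-|y|}\}.
\]
Let $\chi_1(y)$ be a cutoff equal to $1$ for $y\le0$ and to $0$ for $y\ge1$. Pair $L_-b=\lambda a$ with $\chi_1^2a$, using $|V_-|\lesssim e^{y}$. Then pair $L_+a=\lambda b$ with $\chi_1^2b$. This gives $\{1_{y<0}\}\lesssim\mathcal N+\{e^{-|y|}\}$. Hence $\mathcal N\lesssim\{e^{-|y|}\}$, and we normalize the right side to be $1$.

Then $(ra,-rb)/R$ converges locally in $y$, along a subsequence, to a nonzero pair $(f,g)$ with $f',g'\in L^2(\R)$ and
\[
\mathcal L_+f=-\lambda_\infty g,\qquad\mathcal L_-g=-\lambda_\infty f.
\]
At $y=-\infty$ the characteristic exponents satisfy $k^2(k^2-4)=\lambda_\infty^2$. Two of them are imaginary and two are real. Since $f',g'\in L^2$, up to a factor we have $(f,g)\sim e^{ky}(k^2,\lambda_\infty)$ with $k>2$. So $f,g>0$ near $-\infty$. Now
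\[
\big(Q^2(g/Q)'\big)'=\lambda_\infty Qf,\qquad\big(Q'^2(f/|Q'|)'\big)'=\lambda_\infty|Q'|g,
\]
and both Wronskians vanish at $-\infty$. Thus $g/Q$ and $f/|Q'|$ increase as long as they are positive, that is, on all of $\R$. It follows that $Q^2(g/Q)'\ge c>0$ for $y\ge0$. So $g$ grows exponentially, a contradiction.

\emph{Case $\lambda_\infty=0$.} We use the normalization and the notation of Lemma \ref{lem:low} and its proof. Let $P_\pm=\cS V_\pm+2V_\pm$. Since $\dot\omega\la a,b\ra>0$, \eqref{A2} gives
\begin{equation}\label{A3}
R\pd_R\cQ\le\{R\pd_RV\}=-2\mathcal N+\{\cS V\}=-4+\{P\}.
\end{equation}
We need three limits.

First, $\lambda c\to0$. Pair $L_-b=\lambda a$ with $\phi\chi_M$, where $\chi_M$ rises linearly from $0$ to $1$ on $-2M\le y\le-M$. By \eqref{theta}, $|\lambda c|\lesssim\lambda\sqrt M+M^{-1/2}+\sqrt{n_\ell M}/R$. Let $R\to\infty$ and then $M\to\infty$. In particular $\lambda\|a\|\to0$.

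Second, $b_1\to0$ in $L^2(y>-M)$ for each $M$, and $\sqrt{n_\ell}\,d/R\to0$. Indeed
\[
r^2\phi^2\theta'=\int_r^\infty\phi\,(\lambda a-n_\ell b/s^2)\,s^2ds .
\]
Young's inequality gives $\|\phi\theta'\|_{L^2(y>-M)}\lesssim_M\lambda\|a\|+\sqrt{n_\ell}/R\to0$. The claim on $b_1$ follows by Hardy's inequality. By \eqref{theta}, $Mn_\ell d^2/R^2\lesssim1+o(1)$ for each $M$. Together with $|\theta-d|^2\lesssim R|y|/r$ for $y\le0$, we also get $\int e^{-y_-}b_1^2\,d\nu\to0$.

Third, pair $L_+a=\lambda b$ with $\psi$. This gives $\lambda\la b,\psi\ra=(n_\ell-2)cR^{-2}\int\psi^2dr$, which tends to $0$. Hence
\begin{equation}\label{A4}
\lambda d\to0,\qquad\lambda cd=2E_c+o(1).
\end{equation}
It follows that $L_+w=\lambda b-(n_\ell-2)c\psi/r^2\to0$ for bounded $y$. So the weak limit of $w$ lies in $\ker\mathcal L_+$ and is orthogonal to $Q'$, and hence is zero. Since $|\cS V_+|\lesssim R^{-1}+e^{-|y|}$, we obtain
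\begin{equation}\label{A5}
\int P_+w^2d\nu\le2\la L_+w,w\ra+o(1)=2(1-E_c)+o(1).
\end{equation}

Let $L_\pm^{(k)}$ denote $L_\pm$ in the sector $k$. Applying $\cS$ to $L_+^{(1)}\psi=0$ and to $L_-^{(0)}\phi=0$ gives $P_+\psi=-L_+^{(1)}\cS\psi$ and $P_-\phi=-L_-^{(0)}\cS\phi$. Therefore
\begin{align*}
\int P_+a^2d\nu&=-2c\la\cS\psi,\lambda b-(n_\ell-2)a/r^2\ra+\int P_+w^2d\nu,\\
\int P_-b^2d\nu&=-2d\la\cS\phi,\lambda a-n_\ell b/r^2\ra+\int P_-b_1^2d\nu .
\end{align*}
By Lemma \ref{lem:gs} we have $|P_-|\lesssim e^{-y_-}$ and $\|\cS\phi\|+R\|\cS\phi/r\|\lesssim1$. Also $\cS\phi\to yQ'$ and $\cS\psi\to-yQ''$, and $\cS\psi$ decays exponentially in $|y|$. Thus
\[
\la\cS\psi,\phi\ra+\la\cS\phi,\psi\ra\to-\tfrac12,\qquad\la\cS\psi,\psi/r^2\ra=\big(-\tfrac12+o(1)\big)R^{-2}\!\int\psi^2dr .
\]
Insert $a=c\psi+w$ and $b=d\phi+b_1$. By the three limits, only the following terms survive:
\[
\{P\}=-2\lambda cd\big(\la\cS\psi,\phi\ra+\la\cS\phi,\psi\ra\big)+2(n_\ell-2)c^2\la\cS\psi,\psi/r^2\ra+\int P_+w^2d\nu+o(1).
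\]
By \eqref{A4} and \eqref{A5}, $\{P\}\le2E_c-E_c+2(1-E_c)+o(1)$. Then \eqref{A3} gives $R\pd_R\cQ\le-2-E_c+o(1)<0$, a contradiction.
\end{proof}

\end{document}
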